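\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Mixed Monge-Amp\`ere equations with Lipschitz coefficients]{Interior regularity for quadratic mixed Monge-Amp\`ere equations with Lipschitz coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $\D(D^2u,D^2u,G_1(x),\dots,G_{n-2}(x))=f(x)$, where $\D$ is the mixed discriminant. It is the anisotropic, variable coefficient form of the $\sigma_2$ equation. When the $G_i$ are Lipschitz and $f$ is H\"older, we prove a pure interior $C^2$ estimate in every dimension, with no convexity assumption, and we solve the Dirichlet problem. In contrast, H\"older coefficients of any exponent less than one allow solutions that are not $C^1$.
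\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The subject of this paper is the mixed Monge-Amp\`ere equation
\begin{equation}\label{Equation}
\D\big(D^2u,\,D^2u,\,G_1(x),\dots,G_{n-2}(x)\big)=f(x)
\end{equation}
in a domain of $\R^n$, $n\ge3$. Here $f>0$, the $G_i$ are positive definite matrices, and $\D$ is the symmetric multilinear form on symmetric matrices with $\D(A,\dots,A)=\det A$. We call $u$ admissible if $\D(D^2u,I,G_1,\dots,G_{n-2})>0$. For a $C^2$ solution, one of $\pm u$ is admissible. On this branch the equation is elliptic and can be written in concave form, but it is not uniformly elliptic.

When all the $G_i$ equal one matrix $G$, the operator is
\begin{equation}\label{Sigma2}
\D(A,A,G,\dots,G)=\tbinom n2^{-1}\det G\;\sigma_2(G^{-1}A),
\end{equation}
so $G=I$ gives the quadratic Hessian equation $\sigma_2(D^2u)=f$. Variable and distinct $G_i$ come from convex geometry. If one restricts support functions to a hyperplane tangent to the sphere, then prescribing the mixed area measure $S(K,K,C_1,\dots,C_{n-2};\cdot)$ of a body $K\subset\R^{n+1}$ leads to (\ref{Equation}), with $G_i$ the Hessian of the support function of $C_i$ (see \cite{Sch}). The linear problem, in which $K$ appears only once, is studied in \cite{CFGS}.

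A pure interior estimate bounds $D^2u$ in $B_{1/2}$ in terms of $\|u\|_{L^\infty(B_1)}$ alone. Heinz \cite{He} proved one for the Monge-Amp\`ere equation in the plane, and the examples of Pogorelov \cite{P} and Urbas \cite{U} rule it out for $\sigma_k$ with $k\ge3$. For $\sigma_2(D^2u)=1$ the estimate is due to Warren and Yuan \cite{WY} in dimension three, to Shankar and Yuan \cite{SY} in dimension four, and to Li and Wu \cite{LW} in all dimensions. Chen, Zhou and Zhu \cite{CZZ} then allowed H\"older right sides, and Hung, Liu and Trudinger \cite{HLT} allowed Dini right sides. R.~He \cite{RH} obtained a $C^{1,\alpha}$ estimate when $f$ is only bounded between positive constants.

In all of these results the operator has constant coefficients, and its symmetries enter the proofs. For instance, \cite{LW} rests on the Pogorelov estimate of Chou and Wang \cite{CW}, and \cite{HLT} translates and reflects a triple of points. Equation (\ref{Equation}) has neither translation nor rotation invariance. Nor can it be treated by freezing the coefficients. At distance $r$ this changes the operator by as much as $r|D^2u|^2$, while the right side has size one. To our knowledge, it was not known in any dimension $n\geq 3$ whether a pure interior estimate holds for general variable $G_i$, or how much regularity of the $G_i$ it requires. We show that it holds for Lipschitz coefficients, and that this is optimal in the H\"older scale.

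Our standing hypotheses are that, for some $\Lambda\geq 1$,
\begin{equation}\label{Hyp}
\Lambda^{-1}I\le G_i\le\Lambda I,\qquad |G_i(x)-G_i(y)|\le\Lambda|x-y|,\qquad \Lambda^{-1}\le f\le\Lambda .
\end{equation}
The main result is the following.

\begin{thm}\label{C2Estimate}
Let $u\in C^2(B_1)$ solve (\ref{Equation}) in $B_1\subset\R^n$. Assume (\ref{Hyp}), and that $[f]_{C^\beta(B_1)}\le\Lambda$ for some $\beta\in(0,1)$. Then
$$\|u\|_{C^2(B_{1/2})}\le\exp\left(C\big(1+\|u\|_{L^\infty(B_1)}^2\big)\right),$$
where $C$ depends only on $n$, $\Lambda$ and $\beta$.
\end{thm}

\noindent On the way we prove an estimate that uses no continuity of $f$.

\begin{thm}\label{C1aEstimate}
Let $u\in C^2(B_1)$ solve (\ref{Equation}) in $B_1$, and assume (\ref{Hyp}). Then
$$\|u\|_{C^{1,\alpha}(B_{1/2})}\le\exp\left(C\big(1+\|u\|_{L^\infty(B_1)}^2\big)\right),$$
where $\alpha\in(0,1)$ and $C$ depend only on $n$ and $\Lambda$.
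\end{thm}

\noindent Both proofs apply the maximum principle to the difference between a radial average of $u$ and $u$ itself, with a quadratic penalty and on a sequence of shrinking balls. Jin, Liu and Zhang \cite{JLZ} used such a scheme for $\sigma_k$ equations, adapting a test function of Deng, Hu, Huang, Liu, Sheng and Zhang, to show that solutions with small averaging error are regular. There, averages of solutions are subsolutions. This is false for (\ref{Equation}), and we also have no smallness to begin with.

We get around both difficulties with a dichotomy. Let $\delta$ be the distance from the normalized Hessian at the maximum point to the matrices of rank one. Since the operator vanishes on such matrices for every $x$, the leading error from the coefficients carries a factor of $\delta$. If $\delta$ is small, the error is harmless and $u$ is nearly one dimensional. If it is not, the symmetry of third derivatives forces $\Delta u$ to be nearly constant in a weak sense, with a constant of order $1/\delta$. The two regimes overlap when the coefficients are Lipschitz.

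\begin{rem}
Theorems \ref{C1aEstimate} and \ref{C2Estimate}, applied in turn, give an interior $C^2$ estimate for right sides $f(x,u,Du)$ that are H\"older in all variables and bounded between positive constants.
\end{rem}

The estimates are stable under a uniformly elliptic regularization. This lets us solve the Dirichlet problem without boundary estimates for $D^2u$.

\begin{thm}\label{DP}
Let $\Omega\subset\R^n$ be a bounded, uniformly convex $C^2$ domain. Assume (\ref{Hyp}) in $\overline\Omega$, and let $f\in C^\beta(\overline\Omega)$ and $\varphi\in C(\partial\Omega)$. Then (\ref{Equation}) has exactly one admissible solution $u\in C^2(\Omega)\cap C(\overline\Omega)$ with $u=\varphi$ on $\partial\Omega$, and $D^2u$ is locally H\"older continuous.
\end{thm}

\begin{cor}\label{LocalReg}
If (\ref{Hyp}) holds and $f$ is H\"older continuous, then every continuous viscosity solution of (\ref{Equation}) is $C^2$, with locally H\"older continuous Hessian. It is smooth when $f$ and the $G_i$ are.
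\end{cor}

In Schauder theory the coefficients and the right side need the same regularity. Our last result shows that here they do not, even in the case (\ref{Sigma2}).

\begin{thm}\label{Singular}
Let $n\ge3$, and let $\omega$ be a concave modulus of continuity with $\int_0^1dt/\omega(t)<\infty$. There is a uniformly positive definite matrix field $G$ on $B_1$, with modulus of continuity $\omega$, such that (\ref{Equation}) with $G_i=G$ and $f=1$ has a viscosity solution that is not $C^1$. This solution is a uniform limit of classical solutions whose coefficients have modulus $\omega$ and uniform ellipticity bounds.
\end{thm}

\noindent So Theorems \ref{C2Estimate} and \ref{C1aEstimate} fail if the Lipschitz condition in (\ref{Hyp}) is replaced by a $C^\gamma$ bound for any $\gamma<1$, or by the modulus $t|\log t|^p$ for any $p>1$.

Sections \ref{StructureSection} to \ref{AverageSection} contain the tools, and Theorems \ref{C2Estimate} and \ref{C1aEstimate} are proved in Section \ref{C2Section}. The Dirichlet problem and the examples occupy Sections \ref{DPSection} and \ref{SingularSection}. Section \ref{OpenSection} lists some questions, and two routine computations are left to the Appendix.

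%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Structure of the Equation}\label{StructureSection}

This section isolates the properties of the operator that we use. All matrices are symmetric, and $|A|$ is the Frobenius norm. A quadratic form $Q(A)$ and its polarization $Q(A,B)$ are denoted by the same letter. Positive constants that depend only on $n$ and $\Lambda$ (and on $\beta$, when $f$ is assumed H\"older) are called universal and are denoted by $c$ and $C$.

We work with families of quadratic forms $Q_x$, $x\in B_1$, that satisfy
\begin{itemize}
\item[(Q1)] for each $\xi\in\R^n$, the number $Q_x(\xi\otimes\xi)$ is nonnegative and independent of $x$;
\item[(Q2)] $Q_x(A)\le-\Lambda^{-1}|A|^2$ whenever $\tr A=0$;
\item[(Q3)] $|Q_x(A,B)|\le\Lambda|A||B|$ and $|Q_x(A,B)-Q_y(A,B)|\le\Lambda|x-y||A||B|$.
\end{itemize}

To put (\ref{Equation}) in this form we need Alexandrov's inequality \cite{A} (see also \cite[Section 5.5]{Sch}): if $G_0,\dots,G_{n-2}$ are positive definite and $A\neq0$, then
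\begin{equation}\label{Alexandrov}
\D(A,G_0,G_1,\dots,G_{n-2})=0\quad\Longrightarrow\quad \D(A,A,G_1,\dots,G_{n-2})<0 .
\end{equation}
With Section \ref{DPSection} in mind, we treat all of the forms
\begin{equation}\label{Regularized}
Q_x^\eps(A):=\D(A,A,G_1(x),\dots,G_{n-2}(x))+\eps(\tr A)^2,\qquad 0\le\eps\le\eps_0,
\end{equation}
at once, where $\eps_0$ is small and universal.

Fix $x_0\in\overline{B_{1/2}}$ and write $Q^0_{x_0}(A,I)=\tr(aA)$. Mixed discriminants are monotone on nonnegative matrices, so $cI\le a\le CI$. By (\ref{Alexandrov}) and compactness, $Q^0_{x_0}(A)\le-2c|A|^2$ on the hyperplane $\{\tr(aA)=0\}$. Hence $Q^\eps_x(A)\le-c|A|^2$ on the same hyperplane, provided $|x-x_0|$ and $\eps_0$ are universally small. Moreover $Q_x^\eps(\xi\otimes\xi)=\eps|\xi|^4$, because $\det(B+t\,\xi\otimes\xi)$ is affine in $t$.

Now replace $u$ by $z\mapsto\rho^{-2}u(x_0+\rho a^{1/2}z)$, with $\rho$ small and universal. This function solves an equation whose forms satisfy (Q1)--(Q3), with a larger universal $\Lambda$. By (Q2) its Laplacian never vanishes, and we may change its sign. By a covering argument, it is therefore enough to prove the estimates of Theorems \ref{C2Estimate} and \ref{C1aEstimate}, with $B_{1/16}$ in place of $B_{1/2}$, for bounded $C^2$ solutions of
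\begin{equation}\label{Model}
Q_x(D^2u)=f,\qquad \Delta u>0,\qquad \Lambda^{-1}\le f\le\Lambda\qquad\text{in }B_1 .
\end{equation}
From here to the end of Section \ref{C2Section}, $u$ is such a solution.

Let $\Gamma_x:=\{A:\ \tr A>0,\ Q_x(A)\ge0\}$. If $\tr\Theta=1$ and $m:=\tr H>0$, then $P:=H-m\Theta$ is traceless, and expanding $Q_x(P)$ gives
\begin{equation}\label{Polarization}
2Q_x(\Theta,H)=\frac{Q_x(H)}m+m\,Q_x(\Theta)-\frac{Q_x(P)}m .
\end{equation}

\begin{lem}\label{Cone}
Let $\Theta\in\Gamma_x$ have trace one. Then $|\Theta|\le C$, and $Q_x(\Theta,B)\ge0$ for all $B\ge0$. If $\Pi$ is an orthogonal projection of rank two, then $Q_x(\Theta,\Pi)\ge c$.
\end{lem}

\begin{proof}
With $\Theta^0=\Theta-I/n$, (Q2) and (Q3) give $0\le Q_x(\Theta)\le C+C|\Theta^0|-c|\Theta^0|^2$. This bounds $\Theta$. Taking $H=\xi\otimes\xi$ in (\ref{Polarization}) gives $Q_x(\Theta,\xi\otimes\xi)\ge0$, and the second claim follows by linearity. Finally, if $\Pi=\xi\otimes\xi+\eta\otimes\eta$ with $\xi,\eta$ orthonormal, then
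$$Q_x(\Pi)=2Q_x(\xi\otimes\xi)+2Q_x(\eta\otimes\eta)-Q_x(\xi\otimes\xi-\eta\otimes\eta)\ge2\Lambda^{-1},$$
and we use (\ref{Polarization}) with $H=\Pi$.
\end{proof}

For $\Theta$ as in Lemma \ref{Cone}, order the eigenvalues so that $|\theta_1|\ge|\theta_2|\ge\dots\geq|\theta_n|$. Let $\nu$ be a unit eigenvector for $\theta_1$, and put
$$\delta=\delta(\Theta):=|\theta_2|\le C .$$
Since the eigenvalues sum to one,
\begin{equation}\label{NearRankOne}
|\Theta-\nu\otimes\nu|\le C\delta .
\end{equation}
The next lemma is the only place where the dependence of $Q_x$ on $x$ enters.

\begin{lem}\label{TwoPoints}
Let $\Theta\in\Gamma_x$ have trace one, and let $H\in\Gamma_y$ with $|x-y|\le r$. Put $m=\tr H$ and $P=H-m\Theta$. Then
$$2Q_x(\Theta,H)\ge\frac{Q_y(H)}m+m\,Q_x(\Theta)+c\,\frac{|P|^2}m-Cr(\delta+r)\,m .$$
\end{lem}

\begin{proof}
Write $H=m\,\nu\otimes\nu+Z$. Then $|Z|\le C\delta m+|P|$ by (\ref{NearRankOne}), and $|Z|\le Cm$ by Lemma \ref{Cone}. By (Q1) the form $Q_x-Q_y$ vanishes at $\nu\otimes\nu$. Thus (Q3) gives
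$$\frac{|Q_x(H)-Q_y(H)|}m\le Cr|Z|\le Cr\delta m+Cr^2m+\frac{|P|^2}{2\Lambda m}.$$
Insert this in (\ref{Polarization}) and use $-Q_x(P)\ge\Lambda^{-1}|P|^2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Gradient Estimate}\label{GradientSection}

We bound the gradient by doubling variables, as in Ishii and Lions \cite{IL}. The linearized operator may degenerate in one direction, so we make the second variation produce a positive matrix of rank two.

\begin{prop}\label{Gradient}
Let $K=1+\|u\|_{L^\infty(B_1)}$. Then $|Du|\le CK$ in $B_{1/2}$.
\end{prop}

\begin{proof}
Let $\psi(s)=s-\frac12s^{4/3}$. On $(0,1]$ we have $\psi\ge s/2$, $0<\psi'\le1$ and $\psi''=-\frac29s^{-2/3}$. Fix $z\in B_{1/2}$ and $L\ge32K$. Suppose that
$$u(x)-u(y)-L\psi(|x-y|)-128K|y-z|^2$$
has a positive maximum over $x,y\in\overline{B_{1/4}(z)}$. At the maximum, $|y-z|<1/8$ and
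\begin{equation}\label{SmallS}
0<s:=|x-y|<4K/L\le1/8,
\end{equation}
so both points are interior.

Let $X=D^2u(x)$ and $Y=D^2u(y)$, and let $Z$ be the Hessian of $L\psi(|\cdot|)$ at $x-y$. Moving $x$ by $\xi+\zeta$ and $y$ by $\xi$, we get
\begin{equation}\label{SecondVariation}
X(\xi+\zeta,\xi+\zeta)-Y(\xi,\xi)\le Z(\zeta,\zeta)+256K|\xi|^2 .
\end{equation}
In particular $X\le Z$. The operator norm of $Z$ is at most $L/s$ and $\tr X>0$, so the operator norm of $X$ is at most $nL/s$. Also, $X$ has an eigenvalue at most $-\frac29Ls^{-2/3}$, and hence another that is at least $\frac2{9n}Ls^{-2/3}$. Thus $X^2\ge cL^2s^{-4/3}\,\Pi$ for an orthogonal projection $\Pi$ of rank two.

Take $\zeta=tX\xi$ in (\ref{SecondVariation}), with $t=s/((n+1)L)$. Since $t(X-Z)\ge-I$, we obtain
\begin{align*}
Y&\ge X+2tX^2+t^2X(X-Z)X-256KI\\
&\ge X+tX^2-256KI\ \ge\ X+cLs^{-1/3}\,\Pi-256KI .
\end{align*}
We apply the monotone functional $Q_y(\Theta,\cdot)$, where $\Theta=Y/\tr Y$. On the left side,
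$$Q_y(\Theta,Y)=\big(f(y)\,Q_y(\Theta)\big)^{1/2}\le C.$$
On the right side, Lemma \ref{TwoPoints} gives $Q_y(\Theta,X)\ge-Cs\tr X\ge-CL$, and Lemma \ref{Cone} gives $Q_y(\Theta,\Pi)\ge c$. Therefore $Ls^{-1/3}\le CL$, that is, $s\ge c$.

This contradicts (\ref{SmallS}) when $L$ is a large universal multiple of $K$. For such $L$ the function above is nonpositive, and taking $y=z$ gives $|Du(z)|\le L$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Averages at a Maximum Point}\label{AverageSection}

Let $\mu$ be the probability measure on $B_1$ given by
$$d\mu=\frac2{|S^{n-1}|}\,|y|^{2-n}\,dy .$$
In polar coordinates $y=se$, the radius $s$ has density $2s$ and the direction $e$ is uniformly distributed. Given $x$ and $r$, we write $\av{\cdot}$ for the integral with respect to $\mu$, where $u$, $f$ and their derivatives are evaluated at $x+ry$. The quantity that we estimate is
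$$E(x,r):=\av{u}-u(x).$$
We check in the Appendix that
\begin{align}
E&=r^2\av{g(s)\,\Delta u},\label{E0}\\
rE_r-E&=\tfrac12r^2\av{(1-s^2)\,u_{ee}},\label{E1}\\
rE_r-2E&=r^2\av{h(s)\,\Delta u}.\label{E2}
\end{align}
Here $g$ and $h$ are continuous functions on $[0,1]$ that depend only on $n$, with $g>0$ on $[0,1)$, $\av g=1/(4n)$ and $\av h=0$.

Since $u$ is subharmonic, $E$ is nonnegative and increasing in $r$. Using (\ref{E0}) at the radii $r$ and $2r$, and the lower bound for $g$ on $[0,1/2]$, we have
\begin{equation}\label{Mass}
c\,E(x,r)\le r^2\av{\Delta u}\le C\,E(x,2r).
\end{equation}

The first lemma does not use the equation. It says that if $D^2u$ is close to a multiple of a fixed matrix of rank at least two, then $E$ grows quadratically.

\begin{lem}\label{Rigidity}
Let $\Theta$ be a matrix of trace one with $\delta=\delta(\Theta)>0$, and let $P=D^2u-(\Delta u)\,\Theta$. Then
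$$|rE_r-2E|\le C\,\delta^{-1}r^2\av{|P|}.$$
\end{lem}

\begin{proof}
We may assume that $x=0$, that $r=1$ and that $\Theta$ is diagonal. For $\zeta\in W^{1,1}_0(B_1)$ we have $\int\zeta_ku_{jj}=\int\zeta_ju_{jk}$, by approximation. When $j\ne k$ this reads
$$\theta_j\int\zeta_k\,\Delta u=\int\big(\zeta_jP_{jk}-\zeta_kP_{jj}\big).$$
For each $k$ we can take $j\in\{1,2\}$, so that $|\theta_j|\ge\delta$. It follows that
\begin{equation}\label{Korn}
\left|\int(\operatorname{div}W)\,\Delta u\right|\le\frac C\delta\int|DW|\,|P|
\end{equation}
for all vector fields $W\in W^{1,1}_0(B_1)$. We choose
$$W(y)=\frac{y}{|S^{n-1}|\,|y|^n}\int_0^{|y|}2t\,h(t)\,dt .$$
This field vanishes on $\partial B_1$ because $\av h=0$. It satisfies $|W|\le C|y|^{3-n}$ and $|DW|\le C|y|^{2-n}$, and $(\operatorname{div}W)\,dy=h\,d\mu$. The lemma now follows from (\ref{E2}) and (\ref{Korn}).
\end{proof}

We come to the main step. In the statement, $M$ is the size of the Hessian at scale $r$, $b$ is the corresponding change in the gradient, and $\kappa$ is the cost of localizing to a ball of radius $d$.

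\begin{prop}\label{Key}
Let $\overline{B_{2r}(x)}\subset B_1$, $M>0$ and $0<d\le1$. Assume that for some $x_0$ the function
$$E(\cdot,r)-Mr^2d^{-2}\,|\cdot-x_0|^2$$
has a local maximum at $x$, and that
\begin{equation}\label{Size}
E(x,r)\ge\tfrac14Mr^2,\qquad E(x,2r)\le4Mr^2 .
\end{equation}
Put $b=Mr$, $\kappa=b^2/d^2$ and $\lambda=\osc_{B_r(x)}f$. There are constants $c_0$ and $C_0$, depending only on $n$ and $\Lambda$, such that at $(x,r)$:
\begin{itemize}
\item[(a)] if $M\ge C_0(1+\kappa)^{3/2}$, then $rE_r\ge\left(1+\dfrac{c_0}{1+\kappa}\right)E$;
\item[(b)] in all cases, $rE_r\ge\left(2-C_0\sqrt{\lambda+\kappa+b}\right)E$.
\end{itemize}
\end{prop}

\begin{proof}
Let $m=\Delta u$ and $\bar m=\av m$. By (\ref{Mass}) and (\ref{Size}), the numbers $\bar m$, $M$ and $E/r^2$ are comparable. Put
$$\Theta=\frac{D^2u(x)}{m(x)},\qquad\tau=Q_x(\Theta)^{1/2},\qquad P=D^2u-m\,\Theta,\qquad N=r\delta M^2,$$
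where $\delta=\delta(\Theta)$. The number $N$ will measure the error from the coefficients.

{\bf The maximum principle.} At the maximum,
$$\av{D^2u}\le D^2u(x)+2Mr^2d^{-2}I.$$
We apply the monotone functional $2Q_x(\Theta,\cdot)$, and note that $Q_x(\Theta,D^2u(x))=\tau\sqrt{f(x)}$. Using Lemma \ref{TwoPoints} under the integral, we get
$$\av{\frac fm}+\tau^2\bar m+c\av{\frac{|P|^2}m}\le2\tau\sqrt{f(x)}+CMr^2d^{-2}+Cr(\delta+r)\,\bar m .$$
Multiply by $\bar m$. Since $2\tau\bar m\sqrt{f(x)}-\tau^2\bar m^2\le f(x)$ and $b^2\le\kappa$, this gives
$$\bar m\av{\frac fm}+c\,\bar m\av{\frac{|P|^2}m}\le f(x)+C(\kappa+N).$$
Let $f_-=\inf_{B_r(x)}f\ge\Lambda^{-1}$ and $\eta=\lambda+\kappa+N$. Then
$$f_-\left(\bar m\av{\frac1m}-1\right)+c\,\bar m\av{\frac{|P|^2}m}\le C\eta .$$
The expression in parentheses equals $\bar m^{-1}\av{(m-\bar m)^2/m}$, so it is nonnegative. By the Cauchy-Schwarz inequality we conclude that
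\begin{equation}\label{Three}
\bar m\av{\frac1m}\le1+C\eta,\qquad\av{|m-\bar m|}\le CM\sqrt\eta,\qquad\av{|P|}\le C\sqrt\eta .
\end{equation}

The second bound in (\ref{Three}), together with (\ref{E2}) and $\av h=0$, gives
\begin{equation}\label{SmallN}
|rE_r-2E|\le C\sqrt\eta\;E .
\end{equation}
If $N>0$, then the third bound, Lemma \ref{Rigidity} and the identity $\delta M=N/b$ give
\begin{equation}\label{LargeN}
|rE_r-2E|\le C\,\frac{b\sqrt\eta}N\,E\le C\left(\frac bN\sqrt{\lambda+\kappa}+\frac b{\sqrt N}\right)E .
\end{equation}

{\bf Proof of (b).} Use (\ref{SmallN}) if $N\le b$, and (\ref{LargeN}) if $N>b$.

{\bf Proof of (a).} Let $k=1+\kappa$. Then $b\le\sqrt k$ and $\lambda+\kappa\le Ck$. If $N\ge C_1b\sqrt k$, with $C_1$ large and universal, then (\ref{LargeN}) gives $rE_r\ge\frac32E$ and we are done. Otherwise we have
$$\eta\le Ck,\qquad\delta M=N/b\le C\sqrt k .$$
By (\ref{NearRankOne}), $u_{ee}\ge m(\nu\cdot e)^2-C\delta m-|P|$. Let $w=(1-s^2)(\nu\cdot e)^2$. From (\ref{E1}) and (\ref{Three}) we get
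$$rE_r-E\ge\tfrac12r^2\left(\av{wm}-C\sqrt k\right).$$
The Cauchy-Schwarz inequality and the first bound in (\ref{Three}) give
$$\av{wm}\ge\frac{\av{\sqrt w}^2}{\av{1/m}}\ge\frac{cM}k .$$
If $M\ge C_0k^{3/2}$ with $C_0$ large, it follows that $rE_r-E\ge cMr^2/k\ge c_0E/k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Interior $C^2$ Estimate}\label{C2Section}

Here we integrate the inequalities of Proposition \ref{Key} toward $r=0$. Part (a) yields Theorem \ref{C1aEstimate}, and part (b) then yields Theorem \ref{C2Estimate}. We use twice the following fact. The maximum over a closed ball of a $C^1$ function of $(x,r)$ is locally Lipschitz in $r$, and wherever it is differentiable, its derivative is the partial derivative in $r$ at any maximum point.

Let $L=CK\ge1$ be the gradient bound from Proposition \ref{Gradient}. Then
\begin{equation}\label{Start}
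E(x,r)\le Lr\qquad\text{for }x\in\overline{B_{1/4}},\ r\le1/4 .
\end{equation}

\begin{proof}[{\bf Proof of Theorem \ref{C1aEstimate}}]
For $i\ge0$ put
$$b_i=2^{-i}L,\qquad d_i=2^{-i/2}/40,\qquad\kappa_i=b_i^2/d_i^2=1600\cdot2^{-i}L^2 .$$
Let $\rho_0=1/4$ and $\rho_{i+1}=\rho_i-d_i$, so that $\rho_i>1/8$ for all $i$. Finally, let
$$r_0=c_1L^{-2},\qquad r_{i+1}=\tfrac12r_i\exp\big(-(1+\kappa_i)/c_0\big).$$
We choose $c_1\le1/4$ small and universal, so that $b_i/r_i\ge L^3/c_1\ge C_0(1+\kappa_i)^{3/2}$ for all $i$. We claim that
\begin{equation}\label{Halving}
E(x,r)\le b_ir\qquad\text{for }x\in\overline{B_{\rho_i}},\ r\le r_i .
\end{equation}

For $i=0$ this follows from (\ref{Start}). Assume it for $i$, and fix $x_0\in\overline{B_{\rho_{i+1}}}$. For $0<r\le r_i/2$ let
$$\Phi(r)=\max_{x\in\overline{B_{d_i}(x_0)}}\left(\frac{E(x,r)}r-b_i\,\frac{|x-x_0|^2}{d_i^2}\right).$$
By (\ref{Halving}) we have $\Phi\le b_i$, and the expression in parentheses is nonpositive on $\partial B_{d_i}(x_0)$. So when $\Phi(r)\ge b_i/2$, the maximum is interior. Proposition \ref{Key}(a) then applies with $M=b_i/r$ and $d=d_i$. It gives
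$$r\,\Phi'(r)=\frac{rE_r-E}r\ge\frac{c_0b_i}{2(1+\kappa_i)}\qquad\text{a.e. on }\{\Phi\ge b_i/2\}.$$

Suppose that $\Phi(r)>b_i/2$ for some $r\le r_{i+1}$. Then $\Phi$ is increasing on $[r,r_i/2]$, and by the choice of $r_{i+1}$ it gains at least $b_i/2$ there. This contradicts $\Phi\le b_i$. Hence $E(x_0,r)\le r\Phi(r)\le b_{i+1}r$ for $r\le r_{i+1}$, which proves (\ref{Halving}).

Since $\sum\kappa_i\le CL^2$, we have $\log(1/r_i)\le C_2(L^2+i)$ with $C_2\geq 1$ universal. Let $\alpha=(\log2)/C_2$. If $r_{i+1}<r\le r_i$, then $2^{-i}\le2^{L^2+1}r^\alpha$. Using (\ref{Start}) for $r\ge r_0$, we arrive at
\begin{equation}\label{Decay}
E(x,r)\le e^{CL^2}r^{1+\alpha}\qquad\text{for }x\in\overline{B_{1/8}},\ r\le1/4 .
\end{equation}
The density of $\mu$ is bounded below, so (\ref{Mass}) and (\ref{Decay}) give
\begin{equation}\label{Morrey}
\int_{B_r(x)}\Delta u\le e^{CL^2}r^{n-1+\alpha}\qquad\text{for }x\in\overline{B_{1/8}},\ r\le1/8 .
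\end{equation}
As $\Delta u>0$, a standard potential estimate (see the Appendix) turns this into $\|u\|_{C^{1,\alpha}(B_{1/16})}\le e^{CL^2}$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{C2Estimate}}]
Let $b_*\in(0,1)$ be a small universal constant, to be chosen. By (\ref{Decay}) we can find $t_0=e^{-CL^2}\le1/8$ such that
$$t_0^\beta\le b_*,\qquad E(x,2t_0)\le b_*t_0\quad\text{for }x\in\overline{B_{1/8}} .$$
This time we put
$$t_j=2^{-j}t_0,\qquad d_j=2^{-j/4}/128,\qquad\rho_0=1/8,\qquad\rho_{j+1}=\rho_j-d_j,$$
so that $\rho_j>1/16$ for all $j$. We also put
$$\gamma_j=C_3\,b_*^{1/2}\,2^{-\beta j/4},\qquad S_0=b_*t_0,\qquad S_{j+1}=2^{-2+\gamma_j}S_j .$$
The constant $C_3$ is fixed below, independently of $b_*$, and $b_*$ is then chosen so that $\gamma_0\le1/2$. In particular $S_j/t_j\le b_*2^{-j/2}$. We claim that
\begin{equation}\label{Quadratic}
E(x,t_j)\le S_j,\qquad E(x,2t_j)\le4S_j\qquad\text{for }x\in\overline{B_{\rho_j}} .
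\end{equation}

This holds for $j=0$. Assume it for $j$. The second inequality for $j+1$ follows from the first for $j$, because $S_j\le4S_{j+1}$. To prove the first, fix $x_0\in\overline{B_{\rho_{j+1}}}$, and for $t_{j+1}\le r\le t_j$ let
$$\Psi(r)=\max_{x\in\overline{B_{d_j}(x_0)}}\left(E(x,r)-S_j\,\frac{|x-x_0|^2}{d_j^2}\right).$$
The function $\Psi$ is increasing, and $\Psi(t_j)\le S_j$. It suffices to show that $\Psi(t_{j+1})\le S_{j+1}$, and we may assume that $\Psi(t_{j+1})\ge S_j/4$.

Then the maximum is interior for every $r\in[t_{j+1},t_j]$. Proposition \ref{Key}(b) applies with $M=S_j/r^2$ and $d=d_j$, and we have
$$b\le2b_*2^{-j/2},\qquad\kappa\le Cb_*^2\,2^{-j/2},\qquad\lambda\le Cb_*2^{-\beta j}.$$
So $C_0\sqrt{\lambda+\kappa+b}\le\gamma_j$ for a universal choice of $C_3$. Hence, for a.e. $r$,
$$r\,\Psi'=rE_r\ge(2-\gamma_j)E\ge(2-\gamma_j)\Psi .$$
Integrating, $\Psi(t_{j+1})\le2^{-2+\gamma_j}\Psi(t_j)\le S_{j+1}$. This proves (\ref{Quadratic}).

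The series $\sum\gamma_j$ has a universal bound, so $S_j/t_j^2\le C/t_0$ for all $j$. Letting $j\to\infty$ and using (\ref{E0}), we find that $\Delta u\le C/t_0\le e^{CL^2}$ in $B_{1/16}$. Finally, $|D^2u|\le C\Delta u$ by Lemma \ref{Cone}.
\end{proof}

\begin{rem}\label{Uniform}
By the reduction in Section \ref{StructureSection}, Theorems \ref{C2Estimate} and \ref{C1aEstimate} hold for the equations $Q^\eps_x(D^2u)=f$, with constants independent of $\eps\in[0,\eps_0]$. They also hold for every linear combination of the $2\times2$ minors of $D^2u$, with Lipschitz coefficients, that satisfies (Q2).
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Dirichlet Problem}\label{DPSection}

We return to the original coordinates, and write the equations $Q_x^\eps(D^2u)=f$ in Bellman form. The form $Q^\eps_x$ in (\ref{Regularized}) is positive at $I$ and negative definite on a hyperplane, so it has Lorentzian signature. Let $q=Q_x^\eps(I)$. It follows that the form
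$$A\mapsto Q^\eps_x(I,A)^2-q\,Q^\eps_x(A),$$
which is unchanged when a multiple of $I$ is added to $A$, is positive definite on traceless matrices. The positivity is uniform, by compactness. Taking the positive square root, we write this form as $|T_xA|^2$, where the linear map $T_x$ is Lipschitz in $x$ and $T_xI=0$. Define
\begin{equation}\label{Bellman}
\begin{split}
F^\eps(A,x)&:=q^{-1}\left(Q^\eps_x(I,A)-\sqrt{qf+|T_xA|^2}\right)\\
&\phantom{:}=\min_{|\theta|\le1}\left(\tr\big(a_\theta(x)A\big)-\sqrt{1-|\theta|^2}\,\sqrt{f/q}\right),
\end{split}
\end{equation}
where $\tr(a_\theta A)=q^{-1}\big(Q_x^\eps(I,A)-\theta\cdot T_xA\big)$.

We have $F^\eps(A,x)=0$ exactly when $Q_x^\eps(A)=f(x)$ and $Q_x^\eps(I,A)>0$. By a viscosity solution of (\ref{Equation}) we mean a viscosity solution of $F^0(D^2u,x)=0$. The matrices $a_\theta$ have trace one and are uniformly Lipschitz in $x$. For a unit vector $\xi$, the number $p=Q_x^\eps(I,\xi\otimes\xi)$ lies in $[c,C]$, and $|T_x(\xi\otimes\xi)|^2=p^2-\eps q$. Therefore
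\begin{equation}\label{Ellipticity}
a_\theta\ge c\,(1-|\theta|+\eps)\,I .
\end{equation}

We use the following theorem of Safonov \cite{Sa}. Consider a Bellman equation on a bounded domain with the exterior ball property, whose operators are uniformly elliptic and whose coefficients and right sides are uniformly bounded in $C^\beta$. For any continuous boundary data, it has a solution that is continuous up to the boundary and locally $C^{2,\gamma}$, where $\gamma>0$ depends only on $n$, $\beta$ and the ellipticity constants. The interior $C^{2,\gamma}$ norms are controlled by the same quantities, the $C^\beta$ bounds, the distance to the boundary and the supremum of the solution.

\begin{proof}[{\bf Proof of Theorem \ref{DP}}]
For $\eps>0$ the operator $F^\eps$ is uniformly elliptic by (\ref{Ellipticity}). Let $u^\eps\in C^2(\Omega)\cap C(\overline\Omega)$ solve $F^\eps(D^2u^\eps,x)=0$ with boundary data $\varphi$.

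Let $w\in C^2(\overline\Omega)$ vanish on $\partial\Omega$ and satisfy $D^2w\ge I$. If $\phi$ is smooth, then $\phi+C_\phi w$ is a strict subsolution and $\phi-C_\phi w$ is a strict supersolution, for a constant $C_\phi$ that is independent of $\eps$. Hence
\begin{equation}\label{Barrier}
|u^\eps-\phi|\le C_\phi|w|+\sup_{\partial\Omega}|\varphi-\phi|\qquad\text{in }\Omega .
\end{equation}
In particular the $u^\eps$ are uniformly bounded. By Remark \ref{Uniform}, so are their Hessians on each ball $B\subset\subset\Omega$.

The minimum in (\ref{Bellman}) is attained at $\theta=T_xA/\sqrt{qf+|T_xA|^2}$. So in $B$, the function $u^\eps$ also solves the Bellman equation in which $\theta$ is restricted to $|\theta|\le\theta_0$, for some $\theta_0<1$ independent of $\eps$. By (\ref{Ellipticity}) and Safonov's estimate, the $u^\eps$ are locally bounded in $C^{2,\gamma}(B)$ for some $\gamma>0$. A subsequence therefore converges in $C^2_{loc}(\Omega)$ to an admissible solution $u$ of (\ref{Equation}), whose Hessian is locally H\"older. Since $\phi$ is arbitrary in (\ref{Barrier}), $u$ takes the boundary values $\varphi$ continuously.

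For uniqueness, let $v\in C(\overline\Omega)$ be any viscosity solution with the same boundary values. For $t>0$ we have $F^0(D^2u\pm2tI,x)=\pm2t$. Thus $v-u-t|x|^2$ has no interior minimum, and $v-u+t|x|^2$ has no interior maximum. Letting $t\to0$ gives $v=u$.
\end{proof}

The last paragraph of the proof, applied on small balls, shows that a continuous viscosity solution coincides with a classical one. When the data are smooth, Schauder theory gives smoothness. This proves Corollary \ref{LocalReg}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Singular Solutions}\label{SingularSection}

The examples for Theorem \ref{Singular} are sums of a harmonic quadratic in $(x_1,x_2)$ and a function of $x_3$. We take
$$G=I+p(x_3)\,e_2\otimes e_2,\qquad u=\tfrac12(x_1^2-x_2^2)+\psi(x_3),$$
with $p>0$. The nonzero eigenvalues of $G^{-1}D^2u$ are $1$, $-(1+p)^{-1}$ and $\psi''$. By (\ref{Sigma2}),
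$$\tbinom n2\,\D(D^2u,D^2u,G,\dots,G)=p\,\psi''-1 .$$
If $\psi''=2/p$, then $\binom n2^{1/2}u$ solves (\ref{Equation}) with $f=1$.

This solution is admissible. Indeed, by (\ref{Alexandrov}) the number $\D(D^2u,G_0,G,\dots,G)$ has the same sign for all positive definite $G_0$. It is positive for $G_0=G$, because $\tr(G^{-1}D^2u)>0$.

\begin{proof}[{\bf Proof of Theorem \ref{Singular}}]
For small $\eps>0$ let
$$p_\eps(t)=\max\big\{\omega\big((|t|-\eps)^+\big),\,2\eps\big\}.$$
These functions have modulus of continuity $\omega$, and they converge uniformly to $\omega(|t|)$ on $[-1,1]$. Let $\psi_\eps$ be the even function with $\psi_\eps(0)=0$ and $\psi_\eps''=2/p_\eps$. For $t\ge\eps$ we have
$$\psi_\eps'(t)=1+\int_0^{t-\eps}\frac{2\,ds}{\max\{\omega(s),2\eps\}} .$$
Since $1/\omega$ is integrable, the corresponding classical solutions are uniformly Lipschitz. They converge uniformly to a constant multiple of
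$$\tfrac12(x_1^2-x_2^2)+|x_3|+\int_0^{|x_3|}\!\!\int_0^t\frac{2\,ds}{\omega(s)}\,dt .$$
The operator $F^0$ depends continuously on the coefficient matrices. By the stability of viscosity solutions, the limit solves (\ref{Equation}) with $f=1$ and $G=I+\omega(|x_3|)\,e_2\otimes e_2$. It is not differentiable on $\{x_3=0\}$.
\end{proof}

\begin{rem}
If $p$ is Lipschitz and vanishes at the origin, then $\psi''=2/p$ is not integrable, and the example is lost by a logarithm. The construction needs two directions tangent to the singular set, so it has no analogue in the plane.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Open Problems}\label{OpenSection}

Our arguments leave the following questions unanswered.

\begin{enumerate}
\item Does Theorem \ref{C2Estimate} hold for every modulus $\omega$ of the coefficients with $\int_0^1dt/\omega(t)=\infty$? Log-Lipschitz coefficients are the natural test case.
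\item For variable $G_i$, can the square in the exponent of Theorem \ref{C2Estimate} be lowered?
\item For which coefficients $G_i(x,Du)$ is there an interior estimate in terms of $\|u\|_{C^1}$?
\item Is the solution in Theorem \ref{DP} of class $C^2(\overline\Omega)$ when $\Omega$, $\varphi$ and $f$ are smooth and the $G_i$ are only Lipschitz?
\end{enumerate}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Appendix}

We first verify (\ref{E0})--(\ref{E2}). Let $U(\rho)$ and $J(\rho)$ be the means of $u-u(x)$ and $\Delta u$ over $\partial B_\rho(x)$. Integrating $(\rho^{n-1}U')'=\rho^{n-1}J$ twice gives
$$U(tr)=\frac{r^2}{n-2}\int_0^ts\left(1-(s/t)^{n-2}\right)J(sr)\,ds .$$
Since $E=\int_0^12t\,U(tr)\,dt$, Fubini's theorem gives (\ref{E0}) with
$$g(s)=\frac1{n-2}\int_s^1t\left(1-(s/t)^{n-2}\right)dt .$$
From $E=2r^{-2}\int_0^r\rho\,U(\rho)\,d\rho$ we get $rE_r=2U(r)-2E$. This gives (\ref{E2}) with
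$$h(s)=\frac{1-s^{n-2}}{n-2}-4g(s).$$
Testing with $u=|x|^2$ shows that $\av g=1/(4n)$ and $\av h=0$.

For (\ref{E1}), let $\phi(\rho)=u(x+\rho e)$. Then
$$tr\,\phi'(tr)-\phi(tr)+\phi(0)=r^2\int_0^ts\,\phi''(sr)\,ds .$$
Multiply by $2t$, integrate over $t\in(0,1)$ and average over $e$. The left side becomes $rE_r-E$. The right side becomes the average of $r^2\int_0^1s(1-s^2)\phi''(sr)\,ds$, which is the right side of (\ref{E1}).

Next we deduce the $C^{1,\alpha}$ bound from (\ref{Morrey}). Let $\varsigma$ be the restriction of the measure $\Delta u\,dx$ to $B_{1/8}$. Then $\varsigma(B_r(z))\le Ar^{n-1+\alpha}$ for all $z$ and $r$, with $A=e^{CL^2}$. Let $V$ be the Newtonian potential with $\Delta V=\varsigma$. Summing over dyadic annuli gives $|V|+|DV|\le CA$ in $B_1$. For $|x-x'|=t$ it also gives
\begin{align*}
|DV(x)-DV(x')|&\le C\int_{B_{2t}(x)}\left(|x-z|^{1-n}+|x'-z|^{1-n}\right)d\varsigma(z)\\
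&\qquad+Ct\int_{\R^n\setminus B_{2t}(x)}|x-z|^{-n}\,d\varsigma(z)\ \le\ CA\,t^\alpha,
\end{align*}
where we used $0<\alpha<1$. The function $u-V$ is harmonic in $B_{1/8}$ and bounded by $CA$. Hence $\|u\|_{C^{1,\alpha}(B_{1/16})}\le CA$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
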